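\documentclass[10pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\crit}{\mathrm{crit}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Eis}{Eis}

\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
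\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On non-vanishing of central $L$-values for $\GL(n)$\\ under self-dual twists of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an imaginary quadratic field, or any CM field that is solvable and Galois over $\Q$, and let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A_E)$, with $n\geq 2$ arbitrary. We prove that the central value of $L(\Pi\times\tau,s)$ is non-zero for infinitely many conjugate self-dual cuspidal representations $\tau$ of $\GL_2(\A_E)$. More precisely, $\tau$ can be taken to be the base change of a level one eigenform, twisted by a conjugate self-dual Hecke character. There are no local, ordinarity or self-duality assumptions on $\Pi$, and its weight is arbitrary. The proof deforms a critical slope Eisenstein series $p$-adically inside the boundary cohomology of a larger general linear group. As a corollary, every regular self-dual cuspidal representation of $\GL_n(\A_\Q)$ has infinitely many self-dual cuspidal twists on $\GL_4$, of the opposite type, with non-zero central value.
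\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

Given a unitary cuspidal automorphic representation $\Pi$ of $\GL_n$, one often needs a cuspidal $\tau$ on some $\GL_r$ with $L(\Pi\times\tau,\frac12)\neq0$. There are several versions of this problem, according to what is asked of $\tau$:
\begin{enumerate}[(I)]
\item One can ask that $\tau$ be a \emph{finite order character}. Over $\Q$ this is possible for $n\leq4$ \cite{Roh89,Luo05,RY23}.
\item For applications to periods on classical groups, $\Pi$ is (conjugate) self-dual, and $\tau$ must be \emph{(conjugate) self-dual of the opposite type}; see \cite{GJR04}. Under local conditions, Zhang \cite{Zha14} produced such $\tau$ in the unitary case with $r=n-1$.
\item One can ask for $\tau$ as in (II), but of \emph{rank bounded independently of $n$}. For unitary groups it is expected that $r=1$ suffices. Jiang--Zhang \cite{JZ20} proved this for $n\leq 4$, and reduced the general case to a conjecture on global Arthur packets.
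\end{enumerate}
When $r$ is fixed and $n$ is large, the available families of twists are too small for known moment methods. In this paper we solve (III) for regular algebraic $\Pi$ of every rank, over solvable CM and totally real fields. We obtain $r=2$ in the unitary case, and $r=4$ in the orthogonal and symplectic cases.

\subsection{Main result}

Call a unitary cuspidal automorphic representation $\Pi$ of $\GL_n$ \emph{regular} if $\Pi\otimes|\det|^{w/2}$ is regular algebraic for some $w\in\Z$. By Clozel's purity lemma \cite[Lem.\ 4.9]{Clo90}, the archimedean parameter of $\Pi$ at each embedding of the base field into $\C$ then restricts to $\C^\times$ as a sum of $n$ distinct characters $(z/\bar z)^{a}:=(z/|z|)^{2a}$. We call the numbers $a$ the \emph{exponents} of $\Pi$. They all lie in one class $\epsilon(\Pi)\in\frac12\Z/\Z$.

Let $E$ be a CM field with complex conjugation $c$. A representation $\tau$ over $E$ is \emph{conjugate self-dual} if $\tau^c\cong\tau^\vee$. For a cuspidal eigenform $g$ of level one, let $\tau_g$ be the attached unitary representation of $\mathrm{PGL}_2(\A_\Q)$. If $E/\Q$ is solvable and Galois, let $\tau_{g,E}$ be its base change to $E$. This is cuspidal, since $g$ does not have complex multiplication, so that its Galois representations are irreducible on every open subgroup \cite{Rib77}.

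\begin{theoremintro}\label{thm:A}
Let $E$ be a CM field that is Galois over $\Q$ with solvable Galois group. Let $n\geq2$, and let $\Pi$ be a regular cuspidal automorphic representation of $\GL_n(\A_E)$. There exist conjugate self-dual Hecke characters $\psi,\xi$ of $E$, and even integers $k_1,D>0$, such that:
\begin{enumerate}[(a)]
\item The exponents of $\psi$ lie in $\epsilon(\Pi)$, and those of $\xi$ are non-zero integers.
\item For every $k>2k_1$ with $k\equiv k_1\pmod D$, there is a cuspidal eigenform $g$ of level one and weight $k$ with
\[
L\big(\Pi\times(\tau_{g,E}\otimes\psi\xi^m),\tfrac12\big)\neq0\qquad\text{for all integers }m\geq2k.
\]
\end{enumerate}
In particular, $L(\Pi\times\tau,\frac12)\neq0$ for infinitely many twist-inequivalent conjugate self-dual cuspidal representations $\tau$ of $\GL_2(\A_E)$.
\end{theoremintro}

We do not assume that $\Pi$ is conjugate self-dual. On the other hand, we do not reach $r=1$, and the method says nothing about representations that are not regular.

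The proof is $p$-adic, for an auxiliary prime $p$. A standard way to prove central non-vanishing is to join the central values $p$-adically to a non-central value, which is known to be non-zero. There are three obstacles to doing so here.
\begin{enumerate}[(1)]
\item In a family of conjugate self-dual cuspidal twists, every value is central.
\item We have no $p$-adic $L$-function for the family that we need.
\item We do not know that $\Pi$ is ordinary at any prime.
\end{enumerate}
For (1), we let $g$ move in the Coleman family through the critical slope Eisenstein series of weight $k_1$. At that point the central value becomes a product $L(\Pi\otimes\psi,\frac{k_1}2)\,L(\Pi\otimes\psi,1-\frac{k_1}2)$ of non-central values. For (2), we use the cohomology of a locally symmetric space relative to one of its boundary faces. If the central value vanishes, then a certain Hecke eigensystem occurs in this relative cohomology, and occurrence is a $p$-adically closed condition. For (3), twisting by a character with large exponents supplies the only ordinarity that we need.

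One further difficulty is that at critical slope, overconvergent cohomology can be larger than classical cohomology. The difference is governed by an ordinary Eisenstein eigensystem of weight $2-k_1$. We rule this out by a second use of closedness, taking $2-k_1$ to be $p$-adically close to a large positive weight.

\subsection{Application: self-dual twists over totally real fields}

Recall that a self-dual cuspidal representation is \emph{orthogonal} or \emph{symplectic} according to whether its symmetric or exterior square $L$-function has a pole at $s=1$.

\begin{theoremintro}\label{thm:B}
Let $F$ be a totally real solvable Galois extension of $\Q$, for example $F=\Q$. Let $n\geq 2$, and let $\pi$ be a regular cuspidal automorphic representation of $\GL_n(\A_F)$. There are infinitely many regular self-dual cuspidal automorphic representations $\tau$ of $\GL_4(\A_F)$ with
\[
L(\pi\times\tau,\tfrac12)\neq0.
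\]
If $\pi$ is orthogonal (resp.\ symplectic), they can be taken to be symplectic (resp.\ orthogonal).
\end{theoremintro}

\begin{proof}
As $\pi$ has only finitely many self-twists, there is an imaginary quadratic field $E_0$ such that the base change $\Pi$ of $\pi$ to $E=FE_0$ is cuspidal. Take $g$ and $m$ as in Theorem \ref{thm:A}, and let $\tau$ be the automorphic induction of $\tau_{g,E}\otimes\psi\xi^m$ to $F$. Then $\tau$ is self-dual, and $L(\pi\times\tau,\frac12)$ is the non-zero value in Theorem \ref{thm:A}.

At each real place the exponents of $\tau$ are $\pm b\pm\frac{k-1}2$, with $b$ an exponent of $\psi\xi^m$. For $m$ large these four numbers are distinct, so $\tau$ is cuspidal and regular. By (a), we have $\epsilon(\tau)=\epsilon(\pi)+\frac12$. Finally, the archimedean parameters of a self-dual cuspidal representation preserve a form of its type \cite[Thm.\ 1.4.2]{Art13}. Hence a regular self-dual representation of rank at least 2 over $F$ is orthogonal exactly when its exponents are integers.
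\end{proof}

\subsection{Relation to the literature}

To our knowledge, Theorems \ref{thm:A} and \ref{thm:B} are the first unconditional results on (III) that hold for all $n$. Beyond \cite{JZ20}, analytic methods treat small ranks; see for instance \cite{Li09} for $\GL_3\times\GL_2$.

In higher rank, $p$-adic continuation from a non-central value was used by Januszewski \cite{Jan17} and Dimitrov--Januszewski--Raghuram \cite{DJR20}. Their twists are cyclotomic, hence not self-dual, and they assume ordinarity and a gap in the weight. For $\GL_n\times\GL_n$, Liu \cite[\S12]{Liu26} has recently shown, under ordinarity assumptions, that non-vanishing propagates in anticyclotomic families once one non-zero value is given.

The link between the boundary cohomology of general linear groups and Rankin--Selberg $L$-values is due to Harder--Raghuram \cite{HR20}. Clozel--Kret \cite{CK23} used Eisenstein cohomology to detect the vanishing of central values. The idea that cusp forms close to an Eisenstein series inherit its non-vanishing goes back to Mazur \cite{Maz77}. The Coleman families through critical Eisenstein series were studied in \cite{BC06}, and were used to degenerate Euler systems in \cite{LR24}. Twisting by a dominant CM character to avoid ordinarity assumptions is familiar from \cite{BDP13}.

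Our $p$-adic tools are the overconvergent cohomology of Ash--Stevens, Urban and Hansen \cite{AS08,Urb11,Han17}, in the parahoric form of \cite{BW21}, and the $\Theta$-operator used at critical slope in \cite{Col96,Bel12}.

\section{Preliminaries}

\subsection{Notation}

Fix $E$ and $\Pi$ as in Theorem \ref{thm:A}, and a CM type $\Phi$ of $E$. Put $N=n[E:\Q]/2$, so that $N\geq2$. Write $\A=\A_\Q$. Parabolic induction is normalised, and denoted by $\times$. We write $L$ for finite $L$-functions and $\Lambda$ for completed ones.

Let $E^+$ be the maximal totally real subfield of $E$, and $\eta$ the quadratic character of $E/E^+$. For $\epsilon\in\frac12\Z/\Z$ and any $(b_\sigma)_{\sigma\in\Phi}$ in the class $\epsilon$, there is a unitary Hecke character of $E$ with exponent $b_\sigma$ at each $\sigma\in\Phi$ and restriction $\eta^{2\epsilon}$ to $\A_{E^+}^\times$. Indeed, these conditions define a character of the closed subgroup $E^\times E_\infty^\times\A_{E^+}^\times/E^\times$ of the id\`ele class group, and we extend it. Such a character is conjugate self-dual. We fix two of them:
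\begin{itemize}
\item $\xi_0$ has exponent $1$ at every $\sigma\in\Phi$;
\item $\psi_0$ has exponents in $\epsilon(\Pi)$, chosen so that the $N$ exponents of $\Pi\otimes\psi_0$ at the embeddings in $\Phi$ are distinct positive integers $a_1>\dots>a_N$.
\end{itemize}
Fix a prime $p\geq5$ that splits completely in $E$, and above which $\Pi,\psi_0,\xi_0$ are unramified. Fix an isomorphism $\C\cong\C_p$, which we suppress, and normalise $v_p(p)=1$. Each embedding $\sigma:E\to\C$ then determines a place $v(\sigma)$ above $p$, and this is a bijection.

\subsection{A family of automorphic inductions}

For $m\geq0$, let $\pi_m$ be the automorphic induction of $\Pi\otimes\psi_0\xi_0^m$ to $\GL_{2N}(\A)$. It is defined through a tower of cyclic extensions of prime degree, and is compatible with induction of local parameters at every place \cite{AC89,Hen12}. In particular
\begin{equation}\label{eq:AI}
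L(\pi_m\times\tau_g,s)=L\big(\Pi\times(\tau_{g,E}\otimes\psi_0\xi_0^m),s\big).
\end{equation}

\begin{lemma}\label{lem:AI}
\begin{enumerate}[(i)]
\item $\pi_m$ is unitary and cuspidal. Its archimedean parameter is the sum of the two-dimensional representations induced from $(z/\bar z)^{a_i+m}$, for $1\leq i\leq N$.
\item The conductor of $\pi_m$ is prime to $p$, and bounded independently of $m$.
\item We have $\pi_{m,p}=\pi_m^+\times\pi_m^-$, for unramified representations $\pi_m^\pm$ of $\GL_N(\Q_p)$ such that
\[
u_m:=p^{\sum_i(a_i+m)}\,\omega_{\pi_m^+}(p)
\]
equals $u_0u^m$, with $u_0$ and $u$ $p$-adic units. Here $\omega$ denotes the central character.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets of exponents of $\Pi\otimes\psi_0\xi_0^m$ at distinct embeddings of $E$ are disjoint. So at each step of the tower the representation being induced is not Galois invariant, and its induction is cuspidal. This gives (i). For (ii), note that $\xi_0$ has finite order on the integral finite id\`eles.

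For (iii), let $\pi_m^+$ (resp.\ $\pi_m^-$) be the product of the local components of $\Pi\otimes\psi_0\xi_0^m$ at the places $v(\sigma)$ with $\sigma\in\Phi$ (resp.\ $\sigma\notin\Phi$). Suppose $\chi$ is a Hecke character with $\chi_\infty(z)=\prod_\sigma\sigma(z)^{n_\sigma}$, where $n_\sigma\in\Z$. Evaluating $\chi$ on a generator of a power of $v(\sigma)$ shows that $v_p(\chi_{v(\sigma)}(p))=-n_\sigma$. Apply this to $\omega_{\Pi\otimes\psi_0}$ and to $\xi_0$.
\end{proof}

The same argument shows that the value $\xi_0(w)$ of $\xi_0$ on a uniformiser is a $p$-adic unit for each finite place $w\nmid p$.

\subsection{Groups and weights}

Let $G=\GL_{2N+2}/\Q$. We use two upper block-triangular parabolic subgroups:
\[
P=MN_P\ \text{ of type }(2N,2),\qquad Q=HN_Q\ \text{ of type }(N,1,1,N).
\]
Let $J\subset G(\Z_p)$ be the parahoric subgroup of matrices lying in $Q$ modulo $p$. Then $J=N_Q(\Z_p)H(\Z_p)\overline N_1$, where $\overline N_1$ consists of the matrices in the opposite unipotent radical that are trivial modulo $p$. Let
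\[
t=\mathrm{diag}(p^3I_N,\,p^2,\,p,\,I_N),
\]
and let $\Delta\subset G(\Q_p)$ be the monoid generated by $J$ and $t$.

For $k\in2\Z$ and $m\geq0$, put
\[
\nu(k,m)=\big(a_1+m-\tfrac12,\dots,a_N+m-\tfrac12,\ \tfrac{k-1}2,\ \tfrac{1-k}2,\ -a_N-m-\tfrac12,\dots,-a_1-m-\tfrac12\big).
\]
Let $\rho$ be half the sum of the positive roots of $G$. Then $\lambda(k,m):=\rho-\nu(k,m)$ is an integral weight. Let $W_{k,m}$ be the irreducible algebraic representation of $H$ with \emph{lowest} weight $\lambda(k,m)$. Writing $h=(h_1,h_2,h_3,h_4)\in H$, we have
\begin{equation}\label{eq:W}
W_{k,m}=W_{0,0}\otimes(\det h_4/\det h_1)^m(h_3/h_2)^{k/2}.
\end{equation}
There are three simple roots of $G$ outside $H$. Their coroots pair with $\nu(k,m)$ to give
\begin{equation}\label{eq:gaps}
a_N+m-\tfrac k2,\qquad k-1,\qquad a_N+m+1-\tfrac k2.
\end{equation}

\begin{definition}
The pair $(k,m)$ is \emph{wide} if $k\geq2$ and $m\geq2k$.
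\end{definition}

If $(k,m)$ is wide, then $\nu(k,m)$ is strictly dominant, and the outer numbers in \eqref{eq:gaps} are at least $k$. In this case let $V_{k,m}$ be the irreducible algebraic representation of $G$ with lowest weight $\lambda(k,m)$. Its dual has infinitesimal character $\nu(k,m)$, and its $N_Q$-coinvariants are $W_{k,m}$.

\subsection{Locally symmetric spaces and relative cohomology}\label{sec:relative}

Fix $K=K^pJ\subset G(\A_f)$, where $K^p$ is a neat principal congruence subgroup whose level is divisible by the conductors of all the $\pi_m$. Let $S$ be a finite set of primes containing $p$, the primes dividing this level, and the primes above which $E,\Pi,\psi_0$ or $\xi_0$ ramifies. With $K_\infty=\mathrm{SO}_{2N+2}(\R)$, put
\[
X_G=G(\Q)\backslash G(\A)/KK_\infty,\qquad X_P=P(\Q)\backslash G(\A)/KK_\infty.
\]
The space $X_P$ is homotopy equivalent to the Borel--Serre boundary face attached to $P$.

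A left $\C_p[\Delta]$-module $A$ gives local systems on both spaces, through $K\to J$. Let $\HH(A)$ be the total relative cohomology of $X_P\to X_G$ with coefficients in $A$. Thus there is a long exact sequence
\begin{equation}\label{eq:LES}
\cdots\to\HH^i(A)\to\h^i(X_G,A)\xrightarrow{\ \mathrm{res}\ }\h^i(X_P,A)\to\HH^{i+1}(A)\to\cdots.
\end{equation}
It is equivariant for $\T=\T^S[U_p]$, where $\T^S$ is the spherical Hecke algebra over $\C_p$ away from $S$, and $U_p=[JtJ]$.

We recall the usual finite model for these groups (cf.\ \cite[\S4.2]{Urb11}, \cite[\S2.1]{Han17}). Give $G(\A_f)$ the discrete topology, and let $S_\bullet$ be the mapping cone on singular chains of
\[
P(\Q)\backslash G(\A)/K_\infty\longrightarrow G(\Q)\backslash G(\A)/K_\infty.
\]
Then $\mathrm{Hom}_K(S_\bullet,A)$ computes $\HH(A)$, and carries an action of $\T$. By neatness and the Borel--Serre compactification, $S_\bullet$ is homotopy equivalent to a bounded complex of finite free $\Z[K]$-modules. We fix such an equivalence, with its homotopies, and transport the Hecke operators along it. This gives the following.
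\begin{itemize}
\item $\HH(A)$ is computed by a bounded complex $C(A)$, whose terms are finite sums of copies of $A$. The functor $C$ is exact.
\item Each $T\in\T$ is induced by a chain map $\tilde T$ of $C(A)$, and any two of these commute up to a homotopy.
\item The differentials, chain maps and homotopies are matrices over $\C_p[\Delta]$ that do not depend on $A$. The entries of $\tilde U_p$ lie in $\Z[JtJ]$.
\end{itemize}

Suppose that $A$ is an orthonormalisable Banach space, on which $\Delta$ acts by bounded operators and $t$ acts compactly. Then $\tilde U_p$ is compact. For $\gamma\in\C_p^\times$, Riesz theory \cite{Ser62} gives a canonical decomposition
\begin{equation}\label{eq:Riesz}
\HH(A)=\HH(A)_\gamma\oplus\HH(A)',
\end{equation}
where $\HH(A)_\gamma$ is finite-dimensional, and $U_p-\gamma$ is nilpotent on the first summand and bijective on the second. The same holds, with $\HH(A)_\gamma=0$, for any module $A$ killed by $t$. For a character $\phi:\T\to\C_p$ with $\phi(U_p)=\gamma$, let $\HH(A)[\phi]$ be the generalised $\phi$-eigenspace in $\HH(A)_\gamma$. Maps of $\T$-modules respect decompositions of the form \eqref{eq:Riesz}, so the operation $[\phi]$ preserves exact sequences of such modules.

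\subsection{Analytic coefficient modules}

Every element of $\overline N_1$ is uniquely a product $\bar n(y)\bar n'$, where $\bar n(y)$ is the elementary matrix with entry $py$ in position $(N+2,N+1)$, and $\bar n'\in\overline N_1$ has entry $0$ in that position. As coordinates on $\overline N_1$ we use $y$ and the remaining lower block entries of $\bar n'$, divided by $p$. They range over $\Z_p$. A coordinate in block $(i,j)$ is given degree $i-j$.

Let $\cA_{k,m}$ be the space of functions $f:Q(\Q_p)\overline N_1\to W_{k,m}(\C_p)$ such that $f(qg)=q\cdot f(g)$ for $q\in Q(\Q_p)$, and such that $f|_{\overline N_1}$ is a power series converging on the closed unit polydisc. We give it the Gauss norm, using a fixed $H(\Z_p)$-stable lattice in $W_{0,0}$. By \eqref{eq:W}, the underlying Banach space does not depend on $(k,m)$.

We let $J$ act by right translation, and $t$ by $\lambda(k,m)(t)^{-1}$ times right translation. This defines an action of $\Delta$ by operators of norm at most $1$, with
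\[
(tf)(\bar n)=f(t^{-1}\bar nt),\qquad\bar n\in\overline N_1.
\]
So $t$ multiplies monomials of degree $d$ by $p^d$, and is compact.

If $(k,m)$ is wide, then sending $v$ to the function $g\mapsto(gv\bmod N_Q)$ embeds $V_{k,m}$ in $\cA_{k,m}$ as a graded subspace of polynomials. We give $V_{k,m}$ the resulting action of $\Delta$. Thus on cohomology with these coefficients, $U_p$ is $\lambda(k,m)(t)^{-1}$ times the automorphic Hecke operator.

From now on, sets of integers carry the \emph{congruence topology}, in which the residue classes form a basis of open sets.

\begin{lemma}\label{lem:continuity}
For each $\delta\in\Delta$, the operator $\delta$ on $\cA_{k,m}$ depends continuously on $(k,m)$, for the operator norm.
\end{lemma}

\begin{proof}
The operator $t$ is independent of $(k,m)$. For $j\in J$, write $\bar nj=nh\bar n''$ using the factorisation of $J$, so that $(jf)(\bar n)=h\cdot f(\bar n'')$. Modulo $p$, the matrix $h$ does not depend on $\bar n$. So as functions of $\bar n$, both $\det h_4/\det h_1$ and $h_3/h_2$ have the form $b(1+pf_0)$, with $b\in\Z_p^\times$ and $f_0$ a power series of norm at most $1$. The powers of such a function depend continuously on the exponent. Now use \eqref{eq:W}.
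\end{proof}

For $k\geq2$, there is a $J$-equivariant map
\[
\Theta=(\partial/\partial y)^{k-1}:\cA_{k,m}\longrightarrow\cA_{2-k,m},\qquad\text{with}\qquad\Theta\circ t=p^{k-1}\,t\circ\Theta.
\]
This is the BGG operator for the middle simple root (cf.\ \cite{Jon11}). Up to a scalar, it is the $(k-1)$-fold left derivative along the lower unipotent subgroup of the middle $\GL_2$. It therefore commutes with right translation, and Bol's identity for that $\GL_2$ gives the transformation law of $\Theta f$. Its kernel $\cB_{k,m}$ consists of the series of degree at most $k-2$ in $y$.

\begin{lemma}\label{lem:BGG}
Let $(k,m)$ be wide. Then $V_{k,m}\subset\cB_{k,m}$, and:
\begin{enumerate}[(i)]
\item $t$ has norm at most $p^{1-k}$ on $\cA_{k,m}/V_{k,m}$;
\item $t$ has norm at most $p^{-k}$ on $\cB_{k,m}/V_{k,m}$;
\item $t$ kills the algebraic cokernel of $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
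Write $\nu=\nu(k,m)$. The graded dual of the space of polynomials in $\cA_{k,m}$ is the generalised Verma module induced from $W_{k,m}^\vee$, with highest weight vector $w_0$ of weight $\nu-\rho$. Its finite-dimensional quotient $V_{k,m}^\vee$ is obtained by killing the singular vectors $X_{-\beta}^{\langle\nu,\beta^\vee\rangle}w_0$, where $\beta$ runs over the three simple roots outside $H$. The submodule generated by the vector for $\beta$ lies in degrees at least $\langle\nu,\beta^\vee\rangle$. For the middle root, this submodule is the image of the transpose of $\Theta$.

Hence $V_{k,m}\subset\cB_{k,m}$. By \eqref{eq:gaps}, moreover, $V_{k,m}$ agrees with $\cA_{k,m}$ in degrees less than $k-1$, and with $\cB_{k,m}$ in degrees less than $k$. This gives (i) and (ii).

For (iii), if $f\in\cA_{2-k,m}$, then $tf$ converges on a polydisc of radius greater than $1$. Integrating it $k-1$ times in $y$ gives an element of $\cA_{k,m}$.
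\end{proof}

\section{Hecke eigensystems}

\subsection{A parameter space}

We put the eigensystems of the representations $\pi_m|\cdot|^{-1/2}\times\tau_g$, and their $p$-adic limits, into one topological space. Let
\[
\cY=\Big(\prod_{\ell\notin S}\C_p\Big)\times\C_p^\times,\qquad\cX=2\Z\times\Z_{\geq0}\times\cY,
\]
with the product topologies. For $\ell\notin S$, the Satake parameter of $\pi_m|\cdot|^{-1/2}$ at $\ell$ has characteristic polynomial
\[
P_{m,\ell}(X)=\prod_{w|\ell}\det\big(X^{f_w}-\ell^{f_w/2}\xi_0(w)^m\,c_w\big).
\]
Here $f_w$ is the residue degree, and $c_w$ is the Satake parameter of $\Pi\otimes\psi_0$ at $w$.

\begin{definition}
For $x=(k,m,(b_\ell)_\ell,\alpha)\in\cX$, let $\phi_x:\T\to\C_p$ be the character with $\phi_x(U_p)=u_m^3\alpha$, whose Satake parameter at each $\ell\notin S$ has characteristic polynomial
\[
P_{m,\ell}(X)\cdot\big(X^2-\ell^{(1-k)/2}b_\ell X+1\big).
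\]
We say $x$ is \emph{obstructed} if $\HH(\cA_{k,m})[\phi_x]\neq0$. When $(k,m)$ is wide, we say $x$ is \emph{classically obstructed} if $\HH(V_{k,m})[\phi_x]\neq0$.
\end{definition}

The numbers $\ell$, $\xi_0(w)$, $u_0$ and $u$ are all $p$-adic units. So $v_p(\phi_x(U_p))=v_p(\alpha)$, and for each $T\in\T$ the function $x\mapsto\phi_x(T)$ is continuous on $\cX$.

\subsection{Cuspidal points}

Let $g=\sum b_r(g)q^r$ be a normalised cuspidal eigenform of level one and weight $k$, and let $\alpha$ be a root of $X^2-b_p(g)X+p^{k-1}$. Put
\[
x(g,\alpha,m)=\big(k,m,(b_\ell(g))_\ell,\alpha\big).
\]

\begin{lemma}\label{lem:local}
The character $\phi_{x(g,\alpha,m)}$ occurs in the $K$-invariants of the finite part of $\pi_m|\cdot|^{-1/2}\times\tau_g$, when $U_p$ acts as $\lambda(k,m)(t)^{-1}[JtJ]$.
\end{lemma}

\begin{proof}
Away from $p$ this follows from the definitions and the choice of $K^p$. At $p$, write $\tau_{g,p}=\mu\times\mu^{-1}$, with $\mu$ unramified and $p^{(k-1)/2}\mu(p)=\alpha$. By the geometric lemma, the normalised Jacquet module along $Q$ of the induced representation has the unramified subquotient
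\[
\pi_m^+|\cdot|^{-1/2}\otimes\mu\otimes\mu^{-1}\otimes\pi_m^-|\cdot|^{-1/2}.
\]
On this, $t$ acts by $\big(p^{N/2}\omega_{\pi_m^+}(p)\big)^3\mu(p)$. The $J$-invariants surject onto the $H(\Z_p)$-invariants of the Jacquet module, and this map carries $[JtJ]$ to $\delta_Q(t)^{-1/2}t$ \cite[\S\S3.3, 4.1]{Cas95}. Since $\lambda=\rho-\nu$, we have
\[
\lambda(k,m)(t)^{-1}\delta_Q(t)^{-1/2}=p^{\,3\sum_i(a_i+m-1/2)+(k-1)/2}.
\]
The product of these two numbers is $u_m^3\alpha$.
\end{proof}

\subsection{Eisenstein points}

For any $k\in2\Z$, positive or not, put
\[
x^{\ord}(k,m)=\big(k,m,(1+\ell^{k-1})_\ell,1\big),\qquad x^{\crit}(k,m)=\big(k,m,(1+\ell^{k-1})_\ell,p^{k-1}\big).
\]
On $\T^S$, both give the eigensystem of $\pi_m|\cdot|^{-1/2}\times|\cdot|^{(k-1)/2}\times|\cdot|^{(1-k)/2}$. We record two properties:
\begin{itemize}
\item[(E1)] The map $(k,m)\mapsto x^{\ord}(k,m)$ is continuous.
\item[(E2)] The characters attached to $x^{\crit}(k,m)$ and $x^{\ord}(2-k,m)$ agree on $\T^S$. On $U_p$, the first is $p^{k-1}$ times the second.
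\end{itemize}

The critical points are limits of cuspidal points. This is well known (cf.\ \cite{BC06}).

\begin{proposition}[Coleman]\label{prop:Coleman}
Let $k_1\geq4$ be even, and let $\cU\subset\cY$ be a neighbourhood of $((1+\ell^{k_1-1})_\ell,p^{k_1-1})$. There is an even $D>0$ with the following property. For every $k>2k_1$ with $k\equiv k_1\pmod D$, there are a cuspidal eigenform $g$ of level one and weight $k$, and a root $\alpha$ as above, such that
\[
((b_\ell(g))_\ell,\alpha)\in\cU\qquad\text{and}\qquad v_p(\alpha)=k_1-1.
\]
\end{proposition}

\begin{proof}
Let $\mathcal{E}$ be the level one Eisenstein series of weight $k_1$. Then $\mathcal{E}(z)-\mathcal{E}(pz)$ has the given eigenvalues, and has constant term $0$ at infinity. It is therefore an overconvergent cuspidal eigenform of tame level one. By \cite{Col97}, the overconvergent cusp forms of slope at most $k_1-1$ form a finite free Hecke module over a small disc around $k_1$ in weight space, compatibly with specialisation. Hence in every weight $k$ close enough to $k_1$, there is an eigenform of slope $k_1-1$ with eigenvalues in $\cU$.

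If $k>2k_1$, this form is classical of level $\Gamma_0(p)$ by \cite{Col96}. Its slope is neither $0$ nor $k-1$, so it is cuspidal. Its slope is not $(k-2)/2$, so it is old at $p$.
\end{proof}

\section{Central $L$-values via cohomology}

In this section $(k,m)$ is wide, $V=V_{k,m}$, and we work over $\C$. We show that vanishing of the central value makes a cuspidal point classically obstructed, whilst Eisenstein points of large weight are not classically obstructed.

\subsection{Automorphic description of the restriction map}\label{sec:Franke}

Let $\sF_G$ be the space of all automorphic forms on $G(\Q)\backslash G(\A)$, with no condition at the centre. Let $\sF_P$ be the analogous space on $M(\Q)N_P(\A)\backslash G(\A)$; it is induced from the space of automorphic forms on $M$. We use the following results.

\begin{itemize}
\item[(F1)] For $R\in\{G,P\}$ there is a Hecke-equivariant isomorphism
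\[
\h^\bullet(X_R,V)\cong\h^\bullet(\mathfrak g,K_\infty;\sF_R\otimes V)^K,
\]
under which $\mathrm{res}$ is induced by the constant term $\sF_G\to\sF_P$. For $G$ this is Franke's theorem \cite[Thm.\ 18]{Fra98}. For $P$, averaging over $N_P(\Q)\backslash N_P(\A)$ does not change de Rham cohomology, and one applies Shapiro's lemma and Franke's theorem for $M$.

\item[(F2)] The space $\sF_G$ is a direct sum of submodules indexed by cuspidal supports. Each summand is spanned by the Laurent coefficients of the corresponding cuspidal Eisenstein series, at points in the closed positive chamber \cite[Thm.\ 1.4]{FS98}. The same holds for $M$, and so for $\sF_P$.

\item[(F3)] A cuspidal support for $G$ is a multiset of cuspidal representations of smaller general linear groups. It is determined by its Satake parameters outside $S$ \cite[Thm.\ 4.4]{JS81}.
\end{itemize}

We make (F2) explicit in the case we need. Let $I(s)=\sigma_1|\cdot|^{s_1}\times\dots\times\sigma_r|\cdot|^{s_r}$, where the $\sigma_i$ are cuspidal with central characters of finite order. For $s_0\in\R^r$, let $I\langle s_0\rangle$ be the space of functions on $G(\A)$ spanned by the derivatives at $s_0$, of all orders, of holomorphic sections of $I(s)$. Let $I$ be the space of flat sections, $\cO$ the ring of holomorphic germs at $s_0$, and $\cD$ the $\cO$-module of finite order functionals on $\cO$. Then
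\[
I\langle s_0\rangle=\cD\otimes_{\cO}(\cO\otimes I)=\cD\otimes I.
\]
So a family of intertwining maps out of $I(s)$ that is holomorphic at $s_0$ induces a map of $(\mathfrak g,K_\infty)\times G(\A_f)$-modules out of $I\langle s_0\rangle$. Filtering $\cD$ by order gives two further facts. A holomorphic family $I(s)\to I'(s)$ that is bijective at $s_0$ induces an isomorphism $I\langle s_0\rangle\to I'\langle s_0\rangle$. Also, a function in $\cO$ that vanishes at $s_0$ acts locally nilpotently on $I\langle s_0\rangle$.

Suppose that $s_0$ is strictly decreasing, and that the Eisenstein series attached to $I(s)$ are holomorphic at $s_0$. Then
\begin{equation}\label{eq:Eis}
\Eis:I\langle s_0\rangle\longrightarrow\sF_G
\end{equation}
is an isomorphism onto the summand with the cuspidal support of $I(s_0)$. It is surjective by (F2), as there is only one dominant ordering of this support. It is injective because the constant term of $\Eis(f)$ along the inducing parabolic is $f$ plus terms with other exponents. The same applies to $M$.

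\subsection{Cuspidal points}

\begin{proposition}\label{prop:cuspidal}
Let $g$ have weight $k$. If $L(\pi_m\times\tau_g,\frac12)=0$, then $x=x(g,\alpha,m)$ is classically obstructed.
\end{proposition}

\begin{proof}
By \eqref{eq:LES}, it is enough to show that $\mathrm{res}$ is not surjective on generalised $\phi_x$-eigenspaces.

First, the target $Y:=\h^\bullet(X_P,V)[\phi_x]$ is non-zero. Indeed, the cohomology of $X_P$ is induced from the cohomology of $M$ with coefficients in $\h^\bullet(\mathfrak n_P,V)$ \cite[\S4.2]{HR20}. The representation $\pi_m|\cdot|^{-1/2}\times\tau_g$ has infinitesimal character $\nu(k,m)$. So by Kostant's theorem, $\h^\bullet(\mathfrak n_P,V)$ has a summand whose dual has the infinitesimal character of $(\pi_m|\cdot|^{-1/2}\otimes\tau_g)\delta_P^{1/2}$. This regular algebraic cuspidal representation contributes to cohomology with those coefficients. It does so for every character of $\pi_0(M(\R))$, as both blocks of $M$ have even size \cite[Lem.\ 3.14]{Clo90}. Now Lemma \ref{lem:local} gives $Y\neq0$.

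Next, put
\[
I(s)=\tau_g|\cdot|^{s_1}\times\pi_m|\cdot|^{s_2},\qquad I'(s)=\pi_m|\cdot|^{s_2}\times\tau_g|\cdot|^{s_1},\qquad s_0=(0,-\tfrac12).
\]
Writing $z=s_1-s_2$, the standard intertwining operator $\mathcal M(s):I(s)\to I'(s)$ has the form
\[
\mathcal M(s)=\frac{\Lambda(\tau_g\times\pi_m^\vee,z)}{\varepsilon(\tau_g\times\pi_m^\vee,z)\,\Lambda(\tau_g\times\pi_m^\vee,z+1)}\;\mathcal N(s).
\]
The normalised operator $\mathcal N(s)$ is holomorphic for $\mathrm{Re}(z)\geq0$, since all local components are unitary and generic \cite[\S I.10]{MW89}. The completed $L$-function is entire because $2N\neq2$, and it is non-zero at $\frac32$. So $\mathcal M(s)$ is holomorphic at $s_0$. The only non-zero proper constant terms of the Eisenstein series of $f$ are $f$ and $\mathcal M(s)f$, so the Eisenstein series is holomorphic at $s_0$ too \cite[\S IV.1.9]{MW95}.

By (F3), only the cuspidal support of $I(s_0)$ contributes to the $\phi_x$-eigenspaces. Its summand in $\sF_G$ is $I\langle s_0\rangle$, by \eqref{eq:Eis}. Since $2N>2$, its summand in $\sF_P$ is $I'\langle s_0\rangle$. The constant term map between them is induced by $\mathcal M(s)$.

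Now suppose that $L(\pi_m\times\tau_g,\frac12)=0$. The archimedean factor is finite at $\frac12$, so complex conjugation gives $\Lambda(\tau_g\times\pi_m^\vee,\frac12)=0$. Hence
\[
\mathcal M(s)=(z-\tfrac12)\,\mathcal M_1(s),
\]
where $\mathcal M_1(s)$ is a family of intertwining operators holomorphic at $s_0$. The constant term map therefore factors through the endomorphism $Z$ of $I'\langle s_0\rangle$ induced by $z-\frac12$. By (F1), the image of $\mathrm{res}$ in $Y$ lies in $ZY$. But $Z$ is locally nilpotent, so it is nilpotent on the non-zero finite-dimensional space $Y$. Thus $ZY\neq Y$.
\end{proof}

\subsection{Eisenstein points}

\begin{proposition}\label{prop:Eisenstein}
If $k\geq2N+4$, then neither $x^{\ord}(k,m)$ nor $x^{\crit}(k,m)$ is classically obstructed.
\end{proposition}

\begin{proof}
Put $s_0=(\frac{k-1}2,-\frac12,\frac{1-k}2)$, and
\[
I(s)=|\cdot|^{s_1}\times\pi_m|\cdot|^{s_2}\times|\cdot|^{s_3},\qquad I'(s)=\pi_m|\cdot|^{s_2}\times|\cdot|^{s_1}\times|\cdot|^{s_3}.
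\]
By \eqref{eq:LES}, (F1) and (F3), it is enough to show that the constant term $\sF_G\to\sF_P$ is an isomorphism on the summands with the cuspidal support of $I(s_0)$.

The successive differences in $s_0$ are $\frac k2$ and $\frac k2-1$. Both exceed $N+\frac12$, so $s_0$ is in the region of absolute convergence, and \eqref{eq:Eis} identifies the summand of $\sF_G$ with $I\langle s_0\rangle$. For $M$, the representation $\pi_m$ must occupy the first block, as $2N>2$. So the Eisenstein series $\Eis^M$ of the $\GL_2$ block identifies the summand of $\sF_P$ with $I'\langle s_0\rangle$. For the same reason, the constant term formula \cite[\S II.1.7]{MW95} has a single term:
\[
\Eis(f)_P=\Eis^M(\mathcal M(s)f).
\]
Here $\mathcal M(s):I(s)\to I'(s)$ is the standard operator exchanging the first two blocks. By \S\ref{sec:Franke}, it remains to show that $\mathcal M(s_0)$ is bijective.

Up to a twist, $\mathcal M(s_0)$ is induced from the standard operator
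\begin{equation}\label{eq:swap}
|\cdot|^{k/2}\times\pi_m\longrightarrow\pi_m\times|\cdot|^{k/2}
\end{equation}
on $\GL_{2N+1}(\A)$. This is non-zero, since it is the product of finitely many non-zero local operators and an absolutely convergent Euler product. We check that its source is irreducible at every place.
\begin{itemize}
\item At a prime $\ell$, the unitary generic representation $\pi_{m,\ell}$ is induced from pairwise unlinked segments, whose members have real exponents of absolute value less than $N$. As $\frac k2-1>N$, none of these segments is linked to $|\cdot|^{k/2}$. Irreducibility follows from \cite[Thm.\ 9.7]{Zel80}.
\item At infinity, $\pi_{m,\infty}$ is tempered, generic and self-dual. By \cite[Prop.\ 5.3]{CS98}, the standard module $|\cdot|^{k/2}\times\pi_{m,\infty}$ is irreducible provided that the local factor of $\pi_{m,\infty}$ is finite at $1-\frac k2$. Its value there is $\prod_i\Gamma_\C(1-\frac k2+a_i+m)$, which is finite because $m\geq2k$.
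\end{itemize}
The target of \eqref{eq:swap} has the same local composition factors as the source. So \eqref{eq:swap} is a non-zero map between irreducible representations, and is bijective.
\end{proof}

\section{$p$-adic variation of the obstruction}

\subsection{Classical and overconvergent obstructions}

Part (i) below is the usual small slope control theorem. Part (ii) treats the first slope at which it fails.

\begin{proposition}\label{prop:control}
Let $(k,m)$ be wide.
\begin{enumerate}[(i)]
\item Let $x=(k,m,(b_\ell)_\ell,\alpha)$, with $v_p(\alpha)<k-1$. Then $x$ is obstructed if and only if it is classically obstructed.
\item If $x^{\crit}(k,m)$ is obstructed, then either it is classically obstructed, or $x^{\ord}(2-k,m)$ is obstructed.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the subscripts $k,m$. Suppose that $A$ is one of the quotients $\cA/V$ and $\cB/V$, and that $t$ has norm less than $|\gamma|_p$ on $A$. Then so does $\tilde U_p$ on $C(A)$. Hence $\tilde U_p-\gamma$ is invertible, and $\HH(A)_\gamma=0$.

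In case (i), Lemma \ref{lem:BGG}(i) thus gives $\HH(\cA/V)[\phi_x]=0$. So $\HH(V)[\phi_x]\cong\HH(\cA)[\phi_x]$.

For (ii), let $\phi$ and $\phi'$ be the characters attached to $x^{\crit}(k,m)$ and $x^{\ord}(2-k,m)$. Since $v_p(\phi(U_p))=k-1$, Lemma \ref{lem:BGG}(ii) gives $\HH(V)[\phi]\cong\HH(\cB)[\phi]$. The map $\Theta$ embeds $\cA/\cB$ in $\cA_{2-k,m}$, and it is $\Delta$-equivariant once the action of $t$ on the target is multiplied by $p^{k-1}$. Its cokernel is killed by $t$, by Lemma \ref{lem:BGG}(iii). With (E2), this gives $\HH(\cA/\cB)[\phi]\cong\HH(\cA_{2-k,m})[\phi']$. The long exact sequence for $\cB\subset\cA$ now yields an exact sequence
\[
\HH(V_{k,m})[\phi]\longrightarrow\HH(\cA_{k,m})[\phi]\longrightarrow\HH(\cA_{2-k,m})[\phi'],
\]
and (ii) follows.
\end{proof}

\subsection{Closedness}

We need the stability of exactness under small perturbations.

\begin{lemma}\label{lem:perturb}
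Let $(C,d)$ be a bounded exact complex of $\C_p$-Banach spaces, with continuous differential. If $d'$ is another continuous differential on $C$, and $\|d-d'\|$ is small enough, then $(C,d')$ is exact.
\end{lemma}

\begin{proof}
By the open mapping theorem, there is $B\geq1$ such that every $d$-cocycle $z$ equals $dy$ for some $y$ with $\|y\|\leq B\|z\|$. Put $e=\|d-d'\|$, and suppose that $Be<1$.

Let $d'z=0$. Then $\|dz\|\leq e\|z\|$, so $dz=dz_1$ with $\|z_1\|\leq Be\|z\|$. Hence $z-z_1=dy$ with $\|y\|\leq B\|z\|$. The element $z-d'y=z_1+(d-d')y$ is a $d'$-cocycle of norm at most $Be\|z\|$. Repeating this and summing shows that $z$ is in the image of $d'$.
\end{proof}

\begin{proposition}\label{prop:closed}
The set of obstructed points is closed in $\cX$.
\end{proposition}

\begin{proof}
Let $x_0\in\cX$ be unobstructed, with first coordinates $(k_0,m_0)$, and put $\gamma_0=\phi_{x_0}(U_p)$. Only finitely many characters of $\T$ occur in $\HH(\cA_{k_0,m_0})_{\gamma_0}$. They agree with $\phi_{x_0}$ on $U_p$, so each differs from $\phi_{x_0}$ on $\T^S$. As $\C_p$ is infinite, there is $T\in\T^S$ such that $\phi_{x_0}(T)$ is not an eigenvalue of $T$ on this space.

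Fix a homotopy between $\tilde T\tilde U_p$ and $\tilde U_p\tilde T$, as in \S\ref{sec:relative}. Let $x\in\cX$ have first coordinates $(k,m)$, and put $\gamma=\phi_x(U_p)$. The homotopy extends $\tilde T-\phi_x(T)$ to an endomorphism of the mapping cone of $\tilde U_p-\gamma$ on $C(\cA_{k,m})$. Let $C_x$ be the mapping cone of this endomorphism.

The cohomology of the first cone is an extension of the kernel by the cokernel of $U_p-\gamma$ on the finite-dimensional space $\HH(\cA_{k,m})_\gamma$. Since $U_p-\gamma$ is nilpotent there, we find that
\begin{equation}\label{eq:exact}
C_x\text{ is exact}\iff\phi_x(T)\text{ is not an eigenvalue of }T\text{ on }\HH(\cA_{k,m})_\gamma.
\end{equation}
In particular $C_{x_0}$ is exact.

The Banach spaces underlying $C_x$ do not depend on $x$. Its differential is built from finitely many fixed elements of $\C_p[\Delta]$ and the scalars $\phi_x(U_p)$ and $\phi_x(T)$. By Lemma \ref{lem:continuity}, it varies continuously with $x$ in operator norm. So $C_x$ is exact for all $x$ near $x_0$, by Lemma \ref{lem:perturb}. By \eqref{eq:exact}, these $x$ are unobstructed.
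\end{proof}

\section{Proof of Theorem \ref{thm:A}}

We pass from an ordinary Eisenstein point to a critical one, and from there to cusp forms.

\subsection{An unobstructed ordinary point}

Let $k_0=2N+4$ and $m_0=2k_0$. By Proposition \ref{prop:Eisenstein}, the point $x^{\ord}(k_0,m_0)$ is not classically obstructed. It has slope $0$, so it is unobstructed by Proposition \ref{prop:control}(i). By Proposition \ref{prop:closed} and (E1), there is an even $D_0>0$ such that
\begin{equation}\label{eq:ordinary}
x^{\ord}(k,m)\text{ is unobstructed whenever }k\equiv k_0\text{ and }m\equiv m_0\pmod{D_0}.
\end{equation}
Here $k$ is allowed to be negative.

\subsection{An unobstructed critical point}

Choose an even $k_1\geq2N+4$ with $2-k_1\equiv k_0\pmod{D_0}$. Then choose $m_1\geq2k_1$ with $m_1\equiv m_0\pmod{D_0}$. The point $x^{\ord}(2-k_1,m_1)$ is unobstructed, by \eqref{eq:ordinary}. The point $x^{\crit}(k_1,m_1)$ is not classically obstructed, by Proposition \ref{prop:Eisenstein}. Hence $x^{\crit}(k_1,m_1)$ is unobstructed, by Proposition \ref{prop:control}(ii).

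\subsection{Conclusion}

Apply Proposition \ref{prop:closed} at $x^{\crit}(k_1,m_1)$. We obtain an even $D>0$, and a neighbourhood $\cU\subset\cY$ of $((1+\ell^{k_1-1})_\ell,p^{k_1-1})$, such that $(k,m',y)$ is unobstructed whenever
\[
k\equiv k_1\pmod D,\qquad m'\equiv m_1\pmod D,\qquad y\in\cU.
\]
Replacing $D$ by a multiple, we may assume that Proposition \ref{prop:Coleman} holds for $\cU$ and $D$. Define
\[
\psi=\psi_0\xi_0^{m_1},\qquad\xi=\xi_0^D.
\]
These are conjugate self-dual, and satisfy part (a) of the theorem.

Let $k>2k_1$ with $k\equiv k_1\pmod D$, and take $g$ and $\alpha$ from Proposition \ref{prop:Coleman}. Let $m\geq2k$, and put $m'=m_1+Dm$. Then $(k,m')$ is wide, and $x(g,\alpha,m')$ is unobstructed. As $v_p(\alpha)=k_1-1<k-1$, it is not classically obstructed, by Proposition \ref{prop:control}(i). Proposition \ref{prop:cuspidal} and \eqref{eq:AI} now give
\[
L\big(\Pi\times(\tau_{g,E}\otimes\psi\xi^m),\tfrac12\big)=L(\pi_{m'}\times\tau_g,\tfrac12)\neq0,
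\]
which is part (b).

Finally, $\tau_{g,E}$ is self-dual and fixed by $c$, so $\tau_{g,E}\otimes\psi\xi^m$ is conjugate self-dual. Its two exponents at any embedding differ by $k-1$, so distinct weights $k$ give twist-inequivalent representations. \qed

\begin{remark}
The argument applies to finitely many $\Pi$ at once. One chooses $p$, $S$ and $k_0$ to suit all of them, and intersects the finitely many neighbourhoods at each step. Thus the same forms $g$ give simultaneous non-vanishing.
\end{remark}

\footnotesize
\begin{thebibliography}{DJR20}
\setlength{\itemsep}{0pt}

\bibitem[AC89]{AC89} J.~Arthur and L.~Clozel. \emph{Simple algebras, base change, and the advanced theory of the trace formula}. Ann. of Math. Stud. 120, 1989.

\bibitem[Art13]{Art13} J.~Arthur. \emph{The endoscopic classification of representations: orthogonal and symplectic groups}. AMS Colloq. Publ. 61, 2013.

\bibitem[AS08]{AS08} A.~Ash and G.~Stevens. $p$-adic deformations of arithmetic cohomology. Preprint, 2008.

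\bibitem[BC06]{BC06} J.~Bella\"iche and G.~Chenevier. Lissit\'e de la courbe de Hecke de $\GL_2$ aux points Eisenstein critiques. \emph{J. Inst. Math. Jussieu} 5, 2006.

\bibitem[BDP13]{BDP13} M.~Bertolini, H.~Darmon and K.~Prasanna. Generalized Heegner cycles and $p$-adic Rankin $L$-series. \emph{Duke Math. J.} 162, 2013.

\bibitem[Bel12]{Bel12} J.~Bella\"iche. Critical $p$-adic $L$-functions. \emph{Invent. Math.} 189, 2012.

\bibitem[BW21]{BW21} D.~Barrera Salazar and C.~Williams. Parabolic eigenvarieties via overconvergent cohomology. \emph{Math. Z.} 299, 2021.

\bibitem[Cas95]{Cas95} W.~Casselman. Introduction to the theory of admissible representations of $p$-adic reductive groups. Notes, 1995.

\bibitem[CK23]{CK23} L.~Clozel and A.~Kret. On the central value of Rankin $L$-functions for self-dual algebraic representations of linear groups over totally real fields. Preprint, 2023.

\bibitem[Clo90]{Clo90} L.~Clozel. Motifs et formes automorphes: applications du principe de fonctorialit\'e. In \emph{Automorphic forms, Shimura varieties, and $L$-functions I}. Academic Press, 1990.

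\bibitem[Col96]{Col96} R.~Coleman. Classical and overconvergent modular forms. \emph{Invent. Math.} 124, 1996.

\bibitem[Col97]{Col97} R.~Coleman. $p$-adic Banach spaces and families of modular forms. \emph{Invent. Math.} 127, 1997.

\bibitem[CS98]{CS98} W.~Casselman and F.~Shahidi. On irreducibility of standard modules for generic representations. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 31, 1998.

\bibitem[DJR20]{DJR20} M.~Dimitrov, F.~Januszewski and A.~Raghuram. $L$-functions of $\GL_{2n}$: $p$-adic properties and non-vanishing of twists. \emph{Compos. Math.} 156, 2020.

\bibitem[Fra98]{Fra98} J.~Franke. Harmonic analysis in weighted $L_2$-spaces. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 31, 1998.

\bibitem[FS98]{FS98} J.~Franke and J.~Schwermer. A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups. \emph{Math. Ann.} 311, 1998.

\bibitem[GJR04]{GJR04} D.~Ginzburg, D.~Jiang and S.~Rallis. On the nonvanishing of the central value of the Rankin--Selberg $L$-functions. \emph{J. Amer. Math. Soc.} 17, 2004.

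\bibitem[Han17]{Han17} D.~Hansen. Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality. \emph{J. Reine Angew. Math.} 730, 2017.

\bibitem[Hen12]{Hen12} G.~Henniart. Induction automorphe globale pour les corps de nombres. \emph{Bull. Soc. Math. France} 140, 2012.

\bibitem[HR20]{HR20} G.~Harder and A.~Raghuram. \emph{Eisenstein cohomology for $\GL_N$ and the special values of Rankin--Selberg $L$-functions}. Ann. of Math. Stud. 203, 2020.

\bibitem[Jan17]{Jan17} F.~Januszewski. Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values. arXiv:1708.02616.

\bibitem[Jon11]{Jon11} O.~Jones. An analogue of the BGG resolution for locally analytic principal series. \emph{J. Number Theory} 131, 2011.

\bibitem[JS81]{JS81} H.~Jacquet and J.~Shalika. On Euler products and the classification of automorphic forms II. \emph{Amer. J. Math.} 103, 1981.

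\bibitem[JZ20]{JZ20} D.~Jiang and L.~Zhang. On the non-vanishing of the central value of certain $L$-functions: unitary groups. \emph{J. Eur. Math. Soc.} 22, 2020.

\bibitem[Li09]{Li09} X.~Li. The central value of the Rankin--Selberg $L$-functions. \emph{Geom. Funct. Anal.} 18, 2009.

\bibitem[Liu26]{Liu26} D.~Liu. Eisenstein--Kronecker classes and $p$-adic Rankin--Selberg $L$-functions. arXiv:2612.50575.

\bibitem[LR24]{LR24} D.~Loeffler and \'O.~Rivero. Eisenstein degeneration of Euler systems. \emph{J. Reine Angew. Math.} 814, 2024.

\bibitem[Luo05]{Luo05} W.~Luo. Nonvanishing of $L$-functions for $\GL(n,\A_\Q)$. \emph{Duke Math. J.} 128, 2005.

\bibitem[Maz77]{Maz77} B.~Mazur. Modular curves and the Eisenstein ideal. \emph{Publ. Math. IH\'ES} 47, 1977.

\bibitem[MW89]{MW89} C.~M{\oe}glin and J.-L.~Waldspurger. Le spectre r\'esiduel de $\GL(n)$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 22, 1989.

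\bibitem[MW95]{MW95} C.~M{\oe}glin and J.-L.~Waldspurger. \emph{Spectral decomposition and Eisenstein series}. Cambridge Tracts in Math. 113, 1995.

\bibitem[Rib77]{Rib77} K.~Ribet. Galois representations attached to eigenforms with Nebentypus. In \emph{Modular functions of one variable V}. Lecture Notes in Math. 601, 1977.

\bibitem[Roh89]{Roh89} D.~Rohrlich. Nonvanishing of $L$-functions for $\GL(2)$. \emph{Invent. Math.} 97, 1989.

\bibitem[RY23]{RY23} M.~Radziwi{\l}{\l} and L.~Yang. Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions. Preprint, 2023.

\bibitem[Ser62]{Ser62} J.-P.~Serre. Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques. \emph{Publ. Math. IH\'ES} 12, 1962.

\bibitem[Urb11]{Urb11} E.~Urban. Eigenvarieties for reductive groups. \emph{Ann. of Math.} 174, 2011.

\bibitem[Zel80]{Zel80} A.~Zelevinsky. Induced representations of reductive $p$-adic groups II. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 13, 1980.

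\bibitem[Zha14]{Zha14} W.~Zhang. Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups. \emph{Ann. of Math.} 180, 2014.

\end{thebibliography}

\end{document}
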